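\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title{Zero Cells and the Multiplicity of Coverings by Equal Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A covering of $\R^n$ by unit balls is examined from a typical point, where the spheres can be replaced by hyperplanes. The covering property then bounds the radius of a zero cell, and a controlled random walk is used to find distant points of this cell. It follows that every such covering has a point lying in at least $(e-o(1))n$ balls, whereas topology gives $n+1$. If no point lies in more than $\exp(n^{1/10})$ balls, then the density is also at least $(e-o(1))n$. For these coverings, this improves the 1959 bound of Coxeter, Few and Rogers by the factor $e^{5/2}>12$.
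\end{abstract}
\maketitle

\section{Introduction and Motivations}

A covering of $\R^n$ by unit balls is a codebook that represents every signal with error at most one. There are two classical measures of its waste. The density is the average number of balls containing a point, and the multiplicity is the largest such number. How small they can be in high dimension is a long-standing open problem.

Coxeter, Few and Rogers \cite{CFR} proved that the density is at least $(e^{-3/2}+o(1))n$, and Dumer \cite{Dumer} achieved $(\frac12+o(1))n\ln n$. These are the best bounds recorded in the recent paper \cite{Bukh}. Erd\H{o}s and Rogers \cite{ER} constructed coverings of multiplicity $(e+o(1))n\ln n$, and the constant was lowered to $1.795\ldots$ in \cite{Bukh}. Lebesgue's covering theorem shows that the multiplicity is at least $n+1$. This holds for any locally finite covering by closed sets of bounded diameter, and we know of no published improvement for equal balls. A density bound of order $n\ln n$ has been announced for specially constructed convex bodies \cite{OAI}, but it does not concern the ball.

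Our starting point is the work of Baccelli and O'Reilly \cite{BO} on one-bit compression. They place a typical signal at the origin, and measure the worst error of a hyperplane code by the distance to the farthest point of the cell containing it, the zero cell. For isotropic Poisson hyperplanes of intensity $\gamma$, this distance has order $n^{3/2}/\gamma$. The spheres of a covering of density $\theta$ have area $n\theta$ per unit volume, which suggests cells of radius $\sqrt n/\theta$. The curvature of a unit sphere begins to matter at distance $n^{-1/2}$, and the two lengths agree when $\theta$ has order $n$. We use the same viewpoint and the same quantity. The hyperplanes are now deterministic, so the vertex count of \cite{BO} is not available, and we reach a distant point of the cell by a random walk.

The results are as follows. A covering of multiplicity at most $\exp(n^{1/10})$ has density at least $(e-o(1))n$. Consequently every covering, with no hypothesis, has multiplicity at least $(e-o(1))n$. Thus equal balls cannot attain the topological bound, even up to a factor $2.7$. We do not remove the multiplicity hypothesis from the density bound, and we do not close the gap between $n$ and $n\ln n$. The origin of the constant $e$ and the sources of the techniques are discussed in Section \ref{s:comments}.

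\section{Preliminaries and Notation}

The volume of the unit ball is $\kappa_n$, and $\varphi_v$ is the density of $\mathcal N(0,v)$. The positive semidefinite order is $\preceq$. For a symmetric matrix $A$, the sum of the positive eigenvalues of $A-rI$ is $\tr(A-r)_+$. Operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{HS}$. For a random matrix $B$ of any size, put
\[
\|B\|_r=\big(n^{-1}\E\tr (B^*B)^{r/2}\big)^{1/r}.
\]
These norms satisfy H\"older's inequality. The letter $C$ denotes constants independent of $n$. Throughout,
\[
\ell=n^{0.01},\qquad \tau=\ell^6,\qquad \rho=n^{-0.44},\qquad h(y)=\ln(1+e^{-3y/2}).
\]
The function $h$ is convex and decreasing, with $h''\le\frac94h$.

\subsection{Coverings}

A covering is a locally finite set $\mathcal C\subset\R^n$ such that every point is within distance $1$ of $\mathcal C$. Its multiplicity $M(\mathcal C)$ is the supremum of the number of centers in a closed unit ball. Its density is
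\[
\theta(\mathcal C)=\liminf_{R\to\infty}\kappa_n(2R)^{-n}\,\#(\mathcal C\cap[-R,R]^n).
\]
By averaging, $\theta(\mathcal C)\le M(\mathcal C)$. Rogers \cite{Rogers} showed that a ball of radius $d\ge1$ can be covered by $Cn^{5/2}d^n$ unit balls. Hence a ball of any radius $d$ contains at most
\begin{equation}\label{e:count}
Cn^{5/2}\max(1,d)^nM(\mathcal C)
\end{equation}
centers.

\subsection{Zero cell}

Fix $\xi\notin\mathcal C$. For $c\in\mathcal C$, let
\[
r_c=|c-\xi|,\qquad u_c=\frac{c-\xi}{r_c},\qquad s_c=\frac{n(r_c^2-1)}{2r_c}=n\sinh(\ln r_c).
\]
The point $\xi+x/n$ is outside the ball centered at $c$ exactly when
\begin{equation}\label{e:outside}
\langle u_c,x\rangle<s_c+\frac{|x|^2}{2nr_c}.
\end{equation}
On a sphere $|x|=R$, each ball therefore acts as a hyperplane measurement. When all the right-hand sides are positive, these inequalities describe the zero cell of the hyperplanes. Since $\mathcal C$ is a covering, the cell does not reach the sphere.

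\subsection{Martingales}\label{s:mart}

We use martingales $dX_t=Q_t^{1/2}dB_t$ started at $0$, where $B$ is a Brownian motion, and call $Q_t$ the covariance rate. Suppose $Q_t\preceq\bar Q_t$ with $\bar Q_t$ deterministic. Adding $\int(\bar Q-Q)^{1/2}dB'$, with $B'$ an independent Brownian motion, produces a Gaussian vector $W$ with covariance $\int\bar Q$. By Jensen's inequality, $\E F(X)\le\E F(W)$ for convex $F$. We then say that $X$ is \emph{dominated} by this covariance.

Let $0\preceq Q\preceq C_0I$ and let $J$ be a finite set of vectors. Put $Q^J=Q^{1/2}\Pi Q^{1/2}$, where $\Pi$ projects onto the orthogonal complement of $Q^{1/2}J$. Then
\begin{equation}\label{e:freeze}
0\preceq Q^J\preceq Q,\qquad Q^Ju=0\ \ (u\in J),\qquad \tr Q^J\ge\tr Q-C_0\min(|J|,n).
\end{equation}

\subsection{Three standard facts}

For independent symmetric random matrices $B_i$ (see \cite[Lemma 3.4]{Tropp}),
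\begin{equation}\label{e:tropp}
\E\tr\exp\Big(\sum B_i\Big)\le\tr\exp\Big(\sum\ln\E e^{B_i}\Big).
\end{equation}
If $f$ is a multilinear polynomial of degree $k$ in independent centered variables of variance $1$ and fourth moment at most $b$, then (see \cite[Chapter 10]{OD})
\begin{equation}\label{e:bonami}
\E|f|^4\le (2b)^{Ck}(\E|f|^2)^2 .
\end{equation}
Finally, a function that is analytic and $O(e^{-c|z|})$ on a closed half-plane, with $c>0$, is zero. Indeed, the logarithm of the modulus of a nonzero bounded analytic function is Poisson integrable on the boundary.

\section{Results}

\begin{theorem}\label{t:density}
Let $\alpha_0<e$. For all large $n$, every covering of $\R^n$ by unit balls with $M(\mathcal C)\le\exp(n^{1/10})$ satisfies $\theta(\mathcal C)\ge\alpha_0n$.
\end{theorem}

Since $M(\mathcal C)\ge\theta(\mathcal C)$, this implies the following.

\begin{theorem}\label{t:mult}
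Every covering of $\R^n$ by unit balls has multiplicity at least $(e-o(1))n$.
\end{theorem}

For the rest of the section, suppose that Theorem \ref{t:density} fails along an infinite sequence of dimensions, and fix $\alpha\in(\alpha_0,e)$.

\subsection{Hyperplanes seen from a typical point}

We first extract a finite family of almost orthogonal hyperplanes that still confines the zero cell.

\begin{prop}\label{p:local}
For large $n$, there are at most $e^\tau$ pairs $(u_i,b_i)\in S^{n-1}\times\R$ with the following properties.
\begin{enumerate}
\item[(i)] $|b_i-\tau|\le\tau^{2/3}$ and $\sum_i\varphi_\tau(b_i)\le\alpha n$.
\item[(ii)] $|\langle u_i,u_j\rangle|\le\rho$ for $i\ne j$.
\item[(iii)] If $\ep>0$ is fixed and $X$ is dominated by $(\tau+2\ell)I$, then
\[
\PP\Big(|X|^2\ge\tau n,\ \ \langle u_i,X\rangle\le b_i-\frac\tau2+\frac{|X|^2}{2n}-\ep\ \text{ for all }i\Big)\to0 .
\]
\end{enumerate}
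\end{prop}

\begin{proof}
Take $\xi$ uniform in a suitable large cube. The points $c-\xi$ with $r_c\le2$ then have intensity at most $\alpha_0n/\kappa_n$, and only these centers are considered. With probability $1-o(1)$, none has $s_c<-\tau/4$. Above this level, the $s_c$ have intensity at most $(\alpha_0+o(1))ne^s\,ds$.

Call $c$ \emph{relevant} if $|s_c-\tau/2|\le\tau^{2/3}$. With probability $1-o(1)$ there are at most $e^\tau$ relevant centers. Since $\int e^s\varphi_\tau(s+\tau/2)ds=1$, Markov's inequality shows that $\sum\varphi_\tau(s_c+\tau/2)\le\alpha n$, summed over relevant centers, with probability bounded away from zero.

Two centers at distance $d$ are both relevant only if $\xi$ lies in a ball of squared radius $1-d^2/4+O(\tau/n)$ about their midpoint. If $d>\rho$ and $|d^2-2|>\rho$, then
\[
\max(1,d^2)(1-d^2/4)\le1-\rho^2/4 .
\]
Split the range of $d$ into intervals of length $1/n$ and apply \eqref{e:count}. The expected number of relevant pairs at such distances is at most
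\[
\exp\big(n^{1/10}+O(\tau)-n\rho^2/8\big)=o(1).
\]

For a center that is not relevant, put $t_c=s_c+\tau/2-1$ if $s_c\le4\tau$, and $t_c=s_c$ otherwise. In the first range,
\[
\frac{t_c^2}{2(\tau+2\ell)}\ge s_c+\frac{(s_c-\tau/2)^2}{2\tau}-O(\ell)\ge s_c+\frac{\ell^2}{3}.
\]
In the second range the left side is at least $3s_c/2$. Hence, with probability $1-o(1)$,
\begin{equation}\label{e:irrelevant}
\sum_{c\text{ not relevant}}\exp\Big(-\frac{t_c^2}{2(\tau+2\ell)}\Big)=o(1).
\end{equation}

Fix $\xi$ with all these properties. Go through the relevant centers in increasing order of $s_c$, keeping a center unless it is within $\rho$ of one already kept. The kept centers define $u_i$ and $b_i=s_i+\tau/2$. Property (i) is clear, and (ii) follows from $|d^2-2|\le\rho$.

For (iii), domination gives $\PP(\langle u,X\rangle\ge t)\le\exp(-t^2/(2\tau+4\ell))$ for unit $u$ and $t\ge0$. So with probability $1-o(1)$ the following three statements hold. First, $|X|^2\le n\tau^2$. Second, $\langle u_c,X\rangle<t_c$ for all centers that are not relevant, by \eqref{e:irrelevant}. Third, $\langle u_c-u_i,X\rangle\le\ep/2$ whenever $c$ was discarded in favor of $i$, because $|u_c-u_i|\le2\rho$. For $s_c\le4\tau$, replacing $r_c$ by $1$ in \eqref{e:outside} causes an error $O(\tau^3/n)=o(1)$. Together with the event in (iii), the three statements therefore make $\xi+X/n$ an uncovered point, which is impossible.
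\end{proof}

\subsection{Normals of the hyperplanes near a random point}

The normals need not be isotropic. A small change of covariance corrects this.

\begin{lemma}\label{l:iso}
There is a symmetric matrix $Y$ with $\tr Y=0$ and $\|Y\|\le\ell$ such that the weights $w_i=\varphi_\tau(b_i)\exp(u_i^TYu_i/2)$ satisfy
\[
\sum w_i\le\alpha n,\qquad \tr\Big(\sum w_iu_iu_i^T-\alpha\Big)_+\le8\alpha n/\ell .
\]
\end{lemma}

\begin{proof}
Start with $Y=0$. Let $A=\sum w_iu_iu_i^T$ and let $\mu$ be a median of its eigenvalues. There is a traceless symmetric $Y'$ with $\|Y'\|\le1$ and $\tr(Y'A)=\tr|A-\mu I|$. If this number exceeds $4\alpha n/\ell$, replace $Y$ by $Y-Y'/\ell$. Since $e^{-x}\le1-x+x^2$ for $|x|\le1$, the sum $\sum w_i$ decreases by more than $\alpha n/\ell^2$. So the procedure stops within $\ell^2$ steps. At that time $\tr|A-\mu I|\le4\alpha n/\ell$ and $\mu\le\alpha+4\alpha/\ell$.
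\end{proof}

Put $\Sigma=\tau I+Y$. Fix $c\in\R$ and $L>0$, let $W\sim\mathcal N(0,\Sigma+cI)$, and set $y_i=b_i+L-\langle u_i,W\rangle$. The variance $v$ of $y_i$ satisfies $b_i/v=1+O(\ell^{-2})$. Bounding $\ln\varphi_v$ by its tangent at $b_i$ shows that the density of $y_i$ is at most
\begin{equation}\label{e:density}
\varphi_v(b_i)e^{(y-L)b_i/v}\le(1+o(1))\,w_i\,e^{c/2-L}\,e^{y+o(1)|y|},
\end{equation}
uniformly in $i$ and $y$.

\begin{lemma}\label{l:frame}
Let $X$ be dominated by $\Sigma+cI$. Let $\phi\ge0$ be smooth and convex, with $\phi,|\phi'|\le Ch$. Put $\lambda=\alpha e^{c/2-L}$ and
\[
A_\phi(X)=\sum\phi(b_i+L-\langle u_i,X\rangle)\,u_iu_i^T .
\]
Then
\begin{align}
n^{-1}\E\tr\Big(A_\phi(X)-\lambda\int\phi e^ydy\Big)_+&\le\Big(\lambda\int\phi^2e^ydy\Big)^{1/2}+o(1),\label{e:frame1}\\
n^{-1}\E\tr(A_\phi(X)-r)_+&\le C'e^{-r/C'}+o(1),\qquad r\ge0.\label{e:frame2}
\end{align}
The constant $C'$ and the rates of convergence depend only on $C,c,L,\alpha$.
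\end{lemma}

\begin{proof}
The function $x\mapsto\tr(A_\phi(x)-r)_+=\max_{0\preceq B\preceq I}\tr B(A_\phi(x)-rI)$ is convex, so we may take $X=W$. We show that the $y_i$ can then be made independent at a cost $o(n)$.

Approximate $(x-r)_+$ within $n^{-0.04}$ by a smooth $f$ with $f''(x)=\int e^{\mathrm isx}\mu(ds)$ and $|\mu|(\R)\le Cn^{0.04}$. Put $A=\sum\phi(y_i)u_iu_i^T$, $F=\tr f(A)$ and $\omega_i=|\phi'(y_i)|$. For $i\ne j$, Duhamel's formula gives
\[
|\partial_i\partial_jF|\le\omega_i\omega_j\int\!\!\int_0^1|u_i^Te^{\mathrm istA}u_j|\,|u_j^Te^{\mathrm is(1-t)A}u_i|\,dt\,|\mu|(ds).
\]
By Cauchy--Schwarz,
\begin{equation}\label{e:hess}
\sum_{i\ne j}|\partial_i\partial_jF|\le Cn^{0.04}\Big\|\sum\omega_iu_iu_i^T\Big\|_{HS}^2\le Cn^{0.04}\Big(\sum\omega_i^2+\rho^2\sum_{i\ne j}\omega_i\omega_j\Big).
\end{equation}
Let $c_{ij}=(\tau+c)\langle u_i,u_j\rangle+u_i^TYu_j$ be the off-diagonal covariances, and scale them linearly to zero. Along this interpolation, the derivative of $\E F$ is at most $\sum_{i\ne j}|c_{ij}|\,\E|\partial_i\partial_jF|$ in absolute value. The tangent bound used for \eqref{e:density}, applied in two variables, gives $\E\omega_i\omega_j\le Cw_iw_je^{C|c_{ij}|}$ throughout.

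A unit vector $u$ has $\langle u,u_j\rangle^2\ge2\rho$ for at most $1/\rho$ indices $j$, since the Gram matrix of $k$ normals has norm at most $1+k\rho$. Apply this to the direction of $Yu_i$. For each $i$, all but $n$ indices $j$ have $|c_{ij}|\le Cn^{-0.21}$. The other pairs contribute $o(1)$, because $|c_{ij}|\le2\ell$ and $w_j\le e^{-\tau/3}$. By \eqref{e:hess}, the change in $\E F$ is $O(n^{-0.21}n^{0.04}n^{1.12})=o(n)$.

Now let the $y_i$ be independent. Let $P_0$ project onto the eigenvectors of $\sum w_iu_iu_i^T$ with eigenvalue at most $\alpha+\ell^{-1/2}$. By Lemma \ref{l:iso}, $\sum w_i|u_i-P_0u_i|^2=o(n)$. Replacing $u_i$ by $P_0u_i$ thus changes $A$ by $o(n)$ in expected trace norm. After this replacement, \eqref{e:density} gives
\[
\E A\preceq\Big(\lambda\int\phi e^ydy+o(1)\Big)I,\qquad \E\|A-\E A\|_{HS}^2\le\Big(\lambda\int\phi^2e^ydy+o(1)\Big)n,
\]
and \eqref{e:frame1} follows. For small fixed $s>0$, we have $e^{s\phi}-1\le C\min(e^{-y/2},e^{-3y/2})$. By \eqref{e:tropp},
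\[
\E\tr e^{sA}\le\tr\exp\Big(\sum\E(e^{s\phi(y_i)}-1)P_0u_iu_i^TP_0\Big)\le Cn,
\]
which gives \eqref{e:frame2}.
\end{proof}

\subsection{Distance to a single hyperplane}

The walk will move with variance rate about $a(y)$ in the direction of a hyperplane at distance $y$. The function $p$ below bounds the cost of this slowing down.

\begin{lemma}\label{l:1d}
There are $\ep>0$, $\delta\in(0,\frac18)$, $\vartheta\in(0,\frac\pi2)$, $\beta\in(0,1)$ and smooth functions $a,p$ with the following properties.
\begin{enumerate}
\item[(i)] $0<a\le1$, $a$ is constant near $-\infty$, and $a=1$ near $+\infty$.
\item[(ii)] $p$ is convex, decreasing and affine near $-\infty$. Near $+\infty$, it and its derivatives are $O(e^{-2y})$. Also $p\cos^2\vartheta>(1-\sqrt a)^2$, and $p\ge1$ on $(-\infty,0]$.
\item[(iii)] Let $\partial_t\phi_t=\frac a2\phi_t''+(\frac12-\delta)\phi_t'$ with $\phi_0=p$. For all large $L$, and $T=(L+6\ep)/\delta$,
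\[
\alpha e^{-L}\int\phi_t(y)e^ydy\le\beta,\qquad 0\le t\le T.
\]
\end{enumerate}
\end{lemma}

Here $\phi_t$ is the solution given by the diffusion semigroup. The equation is uniformly parabolic, with coefficients constant outside a compact set. The maximum principle, applied to $\phi_t$ and its derivatives, shows that $\phi_t$ is convex and decreasing. It also shows that the derivatives are bounded and that the bounds $O(e^{-2y})$ persist, uniformly for $t\le T$.

\begin{proof}
For $y\ge0$, define $\pi_0(y)\in(0,1]$ by $y=\pi_0-1-\ln\pi_0$, and put $\pi_0=1$ for $y<0$. Then $\pi_0'=-\pi_0/(1-\pi_0)$ for $y>0$, so $\pi_0^2$ is convex on $[0,\infty)$. The function $N_0=(1/\pi_0-1)/e$ satisfies
\begin{equation}\label{e:e}
(1-\pi_0)^2N_0'=N_0,\qquad N_0(y)\sim e^y\ \ (y\to\infty),\qquad\int\pi_0^2\,dN_0=\frac1e .
\end{equation}
On $(-\infty,y_1]$, with $y_1>0$ small, replace $\pi_0^2$ by the line through its values at $0$ and $y_1$. Mollify with a narrow symmetric kernel, and multiply by a constant slightly larger than one. Since $\alpha<e$, this gives $p$ and $\vartheta$ with $p\cos^2\vartheta>\pi_0^2$ and $\alpha\int|p'|N_0<1$.

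For $a\ge(1-\pi_0)^2$ as in (i), let $N(y)=\exp(y-\int_y^\infty(1/a-1))$, so that $aN'=N$. As $a$ decreases to $(1-\pi_0)^2$, the function $N$ decreases to $N_0$. Fix $a$ with $\alpha\int|p'|N<1$, put $\nu=\min(\frac12,\min a)$, and choose $\ep$ so that
\begin{equation}\label{e:slack}
\alpha e^{6\ep}\int|p'|(N+\ep N^\nu)<1 .
\end{equation}

Let $\mathcal LF=\frac12(aF')'-(\frac12-\delta)F'$. Then $\mathcal LN=\delta N/a$ and $\mathcal LN^\nu\le-\nu N^\nu/(8a)$. Consider
\[
F_t=e^{\delta t}(N+\ep N^\nu)+A_0N^\nu .
\]
For large $A_0$ we have $F_0\ge e^y$. Since $N$ is bounded on $\{a<1\}$, we also have $\partial_tF_t\ge\mathcal LF_t$ for small $\delta$. The function $|\phi_t'|$ solves the equation adjoint to $\partial_tF=\mathcal LF$, so $\int|\phi_{t-s}'|F_s$ is nondecreasing in $s$. Therefore
\[
\int\phi_te^y=\int|\phi_t'|e^y\le\int|\phi'_t|F_0\le\int|p'|F_t .
\]
For $t\le T$, the last integral times $\alpha e^{-L}$ is at most the left side of \eqref{e:slack} plus $O(e^{-L})$.
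\end{proof}

\subsection{A walk toward the far end of the cell}

Fix $\beta<\beta_0<\beta_1<\beta_2<1$, and put
\[
C_0=\frac1{(1-\beta_2)\sin^2\vartheta}.
\]
We choose $L$ large, which determines $T$, and then $\zeta\in(0,\min a)$ small. The walk $X_t$ runs on $[-\tau,T]$ and starts at $0$. Define the gaps
\[
g_i(t)=b_i+L-\langle u_i,X_t\rangle+(\tfrac12-\delta)\max(t,0).
\]

For $t<0$, let $\bar Q_t=I+2Y/\tau$ if $t<-\tau/2$, and $\bar Q_t=I$ otherwise. The covariance rate is $\bar Q_t^{J}$, where $J=\{u_i:g_i(t)=0\}$. Thus a gap that reaches zero stays there until time $0$.

For $0\le s\le\tau/2$, the quadratic variation of $g_i$ up to time $-s$ is at most $u_i^T\Sigma u_i-s$. By the reflection principle and the tangent bound in \eqref{e:density},
\[
\PP(g_i(-s)=0)\le Cw_ie^{-L/2-s/3},
\]
with $C$ absolute. Since $J$ only grows, \eqref{e:freeze} shows that for large $L$,
\begin{equation}\label{e:early}
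\E\int_{-\tau}^0\tr Q_t\,dt\ge(\tau-\ep)n .
\end{equation}
In the same way, for fixed $T_1$ and all $y$,
\begin{equation}\label{e:levels}
\E\,\#\{i:g_i(-T_1)\le y\}\le Cn\,e^{y-T_1/2+o(1)|y|}.
\end{equation}

For $t\ge0$, call $Q$ \emph{admissible} if $0\preceq Q\preceq C_0I$ and, for all $i$,
\[
u_i^TQu_i\le\begin{cases}a(g_i)+\zeta e^{g_i/2},&g_i>0,\\ \zeta,&-\ep<g_i\le0,\\0,&g_i\le-\ep.\end{cases}
\]
Divide $[0,T]$ into $\lceil e^n\rceil$ equal steps. On each step, use a measurably chosen matrix of largest trace among those admissible at the start of the step. With probability $1-o(1)$, all gaps stay above $-2\ep$. In It\^o's formula for the test functions below, the discretization causes an expected error $O(e^{-n/2})$ for each $i$. There are at most $e^\tau$ indices, so we omit these errors.

\begin{prop}\label{p:speed}
If $\zeta$ is small enough, then for large $n$ and all $t\in[0,T)$,
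\[
\E\tr Q_t\ge(1-\ep/T)n .
\]
\end{prop}

The proposition is proved in Subsection \ref{s:speed}. We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{t:density}]
The variable $\int_{-\tau}^T\tr Q_t\,dt$ is at most $(\tau+C_0T)n$. By \eqref{e:early} and Proposition \ref{p:speed}, its mean is at least $(\tau+T-2\ep)n$. It differs from $|X_T|^2$ by a martingale of variance $O(n\tau^2)=o(n^2)$. Hence, with probability bounded away from zero,
\[
|X_T|^2\ge(\tau+T-4\ep)n\qquad\text{and}\qquad\min_ig_i(T)\ge-2\ep .
\]
Since $\delta T=L+6\ep$, on this event
\[
\langle u_i,X_T\rangle\le b_i+\frac T2-4\ep\le b_i-\frac\tau2+\frac{|X_T|^2}{2n}-2\ep\qquad\text{for all }i.
\]
But $X_T$ is dominated by $\Sigma+C_0TI\preceq(\tau+2\ell)I$. This contradicts Proposition \ref{p:local}(iii).
\end{proof}

\subsection{Decorrelation of the gaps}

The gaps are dependent, and the walk is adaptive. Before proving Proposition \ref{p:speed}, we show that revealing a few coordinates provides enough independence.

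Let $K=K(n)\to\infty$. Call a sequence \emph{negligible} if it is $o(K^{-j})$ for every $j$. Call a random matrix $B$ \emph{flat} if $n^{-1}\E\sum_{i,j}|B_{ij}|^4$ is negligible.

Let $\cF$ be a $\sigma$-field, and let $\cI$ be an $\cF$-measurable index set with $|\cI|\le Kn$. Let $(D_i)_{i\in\cI}$ be arbitrary random variables with values in a fixed finite set. Attach an independent Poisson clock of rate one to each index. Let $\cG_s$ be generated by $\cF$, the clocks up to time $s$, and the values $D_i$ whose clocks have rung by then. Take an independent $s_0$, uniform on $[0,K^{-5}]$, include it in all these $\sigma$-fields, and put $\cG=\cG_{s_0}$.

\begin{lemma}\label{l:pin}
Let $\Psi$ be a flat $\cF$-measurable matrix indexed by $\cI$, with $\|\Psi\|\le K$. For a fixed complex function $f$, let $\Delta=\diag(f(D_i)-\E[f(D_i)|\cG])$. Then $\Psi_k=(\Psi\Delta)^k\Psi$ is flat for every fixed $k$.
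\end{lemma}

\begin{proof}
Use induction on $k$. Let $\gamma>0$ be a negligible bound in the definition of flatness for $\Psi_0,\dots,\Psi_{k-1}$. Put $\upsilon=\gamma^{c_k}$, where $c_k>0$ is a small constant. Consider $2k$ consecutive windows of length $\upsilon$ after $s_0$. If clock $i$ rings $m_i$ times in a window, set $\hat\Delta_i=\Delta_im_i/\upsilon$. This estimate is known at the end of the window. Given $D$ and the earlier clocks, its coordinates are independent, with means $\Delta_i$ and variances $|\Delta_i|^2/\upsilon$.

Replace the factors $\Delta$ in a matrix product by estimates from different windows. The result is conditionally unbiased. Its matrix of conditional variances is a sum over the nonempty sets of positions of $\Delta$. If $m$ such positions cut the product into segments $B_0,\dots,B_m$, the corresponding term is
\begin{equation}\label{e:var}
\upsilon^{-m}B_0^\circ|\Delta|^2B_1^\circ\cdots|\Delta|^2B_m^\circ,\qquad B^\circ:=(|B_{ij}|^2)_{i,j}.
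\end{equation}
We have $\|B^\circ\|\le\|B\|^2$ and $\|B^\circ\|_{HS}^2=\sum|B_{ij}|^4$. In both applications below, $B_0$ is one of $\Psi_0,\dots,\Psi_{k-1}$. The expected squared Hilbert--Schmidt norm of \eqref{e:var} is then at most $K^{O(1)}\upsilon^{-2k}\gamma n$.

Estimate $\Psi_k$ by $\hat\Psi_k$, using the first $k$ windows. By \eqref{e:bonami} and \eqref{e:var}, the difference $\hat\Psi_k-\Psi_k$ is flat if $c_k$ is small. Let $B$ have entries $\overline{(\Psi_k)_{ij}}\,|(\Psi_k)_{ij}|^2$, and put $B'=\E[B|\cG_{s_0+k\upsilon}]$. Their absolute row and column sums are $K^{O(1)}$. Since $\hat\Psi_k$ is $\cG_{s_0+k\upsilon}$-measurable,
\[
\E\sum|(\Psi_k)_{ij}|^4=\E\sum(\Psi_k-\hat\Psi_k)_{ij}(B-B')_{ij}+\E\sum(\Psi_k)_{ij}B'_{ij}.
\]
By H\"older's inequality, the first term on the right is $n$ times a negligible quantity.

The second term is $\E\sum\Delta_iZ_i$, where $Z_i=(\Psi_{k-1}B'^T\Psi)_{ii}$. Estimate the factor $\Psi_{k-1}$ using the remaining windows, and call the result $\hat Z$. Unbiasedness gives $\E\sum\Delta_iZ_i=\E\sum\Delta_i\hat Z_i$, and \eqref{e:var} gives $\E|\hat Z|^2\le K^{O(1)}n$. We may replace $\Delta_i$ by $\E[\Delta_i|\cG_{s_0+2k\upsilon}]$, since $\hat Z$ is measurable for this $\sigma$-field.

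The function $\Theta(s)=\E\sum_i|\E[f(D_i)|\cG_s]|^2$ is nondecreasing and at most $CKn$. Averaging over $s_0$ gives
\[
\E\sum_i\big|\E[\Delta_i|\cG_{s_0+2k\upsilon}]\big|^2=\E[\Theta(s_0+2k\upsilon)-\Theta(s_0)]\le CkK^6\upsilon n .
\]
As $\upsilon$ is negligible, Cauchy--Schwarz completes the induction.
\end{proof}

\subsection{Speed of the walk}\label{s:speed}

\begin{proof}[Proof of Proposition \ref{p:speed}]
Let $t=t_n$ be any sequence of starting times of steps, and write $g_i=g_i(t)$. It is enough to exhibit an admissible matrix of large expected trace. It may depend on auxiliary randomness.

\medskip
\emph{Step 1: two test functions.}
By domination and \eqref{e:density}, $\E\sum h(g_i(s))\le Cn$ on $[0,T]$, with $C$ independent of $\zeta$. The process $\max(-g_i(s),0)^3$ vanishes at time $0$ and has drift at most $2\zeta h(g_i(s))$. Thus, for small $\zeta$,
\begin{equation}\label{e:floor}
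\E\,\#\{i:g_i\le-\ep\}\le\frac{C\zeta Tn}{\ep^3}\le\frac{\ep n}{2C_0T}.
\end{equation}

For $0\le s\le t$, let $U_s=\phi_{t-s}+\eta e^{2C_0(t-s)}h$. By Lemma \ref{l:1d}, we can fix $\eta>0$, independent of $\zeta$ and $t$, such that $\alpha e^{-L}\int U_0e^y\le\beta_0$. Since $\phi_{t-s}$ is convex, the drift of $U_s(g_i(s))$ at $g_i(s)=y$ is at most
\[
\tfrac12\zeta e^{y/2}\phi_{t-s}''(y)-\tfrac78\eta C_0h(y).
\]
This is nonpositive for small $\zeta$, which we now fix.

For $-T_1\le s\le0$, put $U_s=U_0*\varphi_{|s|}$. Here the variance rate of $g_i$ is at most one, so the drift is again nonpositive. Let $\cF$ be the past at time $-T_1$, and set $p_i^*=U_{-T_1}(g_i(-T_1))$. It\^o's formula gives
\begin{equation}\label{e:super}
p(g_i)\le p_i^*+\int_{-T_1}^tk_i(s)\langle u_i,dX_s\rangle,\qquad|k_i|\le C,
\end{equation}
with $k_i$ adapted. We also have
\begin{equation}\label{e:U}
U_{-T_1}(y)\le Ce^{-\mu y+\mu^2T_1/2},\qquad\tfrac13\le\mu\le\tfrac43 .
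\end{equation}

Put $z_0=e^{\mathrm i\vartheta}$. There is a function $D\ge0$, taking finitely many values and vanishing near $+\infty$, such that
\begin{equation}\label{e:D}
\frac{D(y)^2}{|z_0+D(y)|^2}\le p(y),\qquad\frac1{|z_0+D(y)|^2}\le\begin{cases}a(y),&y>0,\\ \zeta/2,&y\le0.\end{cases}
\end{equation}
For $y\le0$, take a large constant. For $y>0$, solve $|z_0+D|=a^{-1/2}$. Then $|z_0+D|\ge1+D\cos\vartheta$ and Lemma \ref{l:1d}(ii) make the first inequality strict, so $D$ can be rounded up to a fine grid. Fix $S>0$ such that $D=0$ and $\zeta e^{y/2}\ge C_0$ for $y>S$. Put $D_i=D(g_i)$ and $\chi_i=1_{\{g_i\le S\}}$. Note that $\chi_i\le Cp(g_i)$ and $\chi_i\le Ch(g_i)$.

\medskip
\emph{Step 2: reduction to $Kn$ hyperplanes.}
Let $\cI=\{i:\frac23T_1\le g_i(-T_1)\le\frac43T_1\}$. Applying \eqref{e:frame2} to $\phi=2h(\cdot-\frac43T_1)$ gives
\begin{equation}\label{e:poolframe}
n^{-1}\E\tr\Big(\sum_{i\in\cI}u_iu_i^T-r\Big)_+\le C(T_1)e^{-r/C(T_1)}+o(1).
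\end{equation}
Put $K=\max(e^{2T_1},C(T_1)^2)$. Now let $T_1\to\infty$ with $n$. We do this so slowly that $\rho$ is negligible, as are the $o(1)$ terms in \eqref{e:levels} and in every use of Lemma \ref{l:frame} in this proof. Constants $C$ do not depend on $T_1$.

By \eqref{e:levels}, \eqref{e:super} and \eqref{e:U} with $\mu=\frac23$ and $\mu=\frac43$,
\begin{equation}\label{e:outsideI}
\E\sum_{i\notin\cI}\chi_i\le C\,\E\sum_{i\notin\cI}p_i^*\le Cne^{-T_1/18}=o(n),\qquad\max_{i\in\cI}p_i^*=o(1).
\end{equation}
The event $|\cI|>Kn$ has probability $o(1)$. On it we replace $\cI$ by the empty set. By \eqref{e:freeze}, this costs only $o(n)$ in the final expected trace.

Let $P$ project onto the eigenvectors of $\sum_{\cI}u_iu_i^T$ with eigenvalue at most $K$. Put $v_i=Pu_i$, let $V$ have rows $v_i^T$, $i\in\cI$, and set $\Psi=VV^T-I$. By \eqref{e:poolframe}, $n^{-1}\E\sum_\cI|u_i-v_i|^2$ is negligible, and $P$ has expected corank $o(n)$. Since $\|\Psi\|\le K$ and $|\Psi_{ij}|\le\rho+|u_i-v_i|$, the matrix $\Psi$ is flat.

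Define $\cG$ from $\cF$ and $(D_i)_{i\in\cI}$ as in the previous subsection, and denote conditional expectation given $\cG$ by a bar. Until Step 5, indices range over $\cI$, and vectors of coefficients are identified with diagonal matrices. Put $\omega=\chi+\bar\chi$. We have $V^T\chi V\preceq KI$ and $V^T\chi V\preceq CPA_h(X_t)P$. Apply \eqref{e:frame2} with $c=C_0T$, and use Jensen's inequality for $\bar\chi$. This gives
\begin{equation}\label{e:moments}
\limsup_n\|V^T\omega V\|_r\le Cr,\qquad r\ge2 .
\end{equation}

\medskip
\emph{Step 3: revealing does not raise the cost.}
We claim that
\begin{equation}\label{e:info}
\E\sum(\bar p_i-p_i^*)_+=o(n),\qquad\text{where }\bar p_i=\E[p(g_i)|\cG].
\end{equation}
The left side equals $\E\sum e_i(p(g_i)-p_i^*)$, with $e_i=1_{\{\bar p_i>p_i^*\}}$. Insert \eqref{e:super} and split $u_i=v_i+(u_i-v_i)$. The second part contributes at most $C\sqrt{T_1}\,\E\sum|u_i-v_i|=o(n)$.

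For the first part, condition on $\cF$, $s_0$ and the clocks. If $m$ coordinates are revealed, the vector $(e_i)$ has at most $C^m$ possible values. For each of them, $\sum e_i\int k_i\langle v_i,dX\rangle$ is a continuous martingale with quadratic variation at most $CK^2T_1n$. The expected maximum of these martingales is at most $C(mK^2T_1n)^{1/2}$. Since $\E m\le K^{-4}n$, the claim follows.

Next apply \eqref{e:frame1} to $\phi=U_{-T_1}$ and $X_{-T_1}$, with $c=-T_1$. Here $\lambda\int\phi e^y\le\beta_0$. Also $\lambda\int\phi^2e^y\to0$, by \eqref{e:U} with $\mu=\frac13$ for $y\le T_1/2$ and $\mu=\frac23$ otherwise. Together with \eqref{e:info}, this gives $\E\tr(V^T\bar pV-\beta_0)_+=o(n)$. So there is a projection $P_1$, of expected corank $o(n)$, with
\begin{equation}\label{e:budget}
P_1V^T\bar pVP_1\preceq\beta_1I .
\end{equation}
Moreover, $\bar\chi_i\le C\bar p_i$ and $\E\sum\omega_i=O(n)$. By \eqref{e:outsideI} and \eqref{e:info},
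\begin{equation}\label{e:small}
\E\sum\bar\chi_i\omega_i=o(n).
\end{equation}

\medskip
\emph{Step 4: a resolvent.}
Consider the set of $z$ with $\im z>0$ and $\beta_1|z_0+d|^2<\beta_2|z+d|^2$ for all values $d$ of $D$. It contains the ray $[1,\infty)z_0$ and a half-plane $\im z\ge C_1$. Let $\Omega$ be its component containing both. Put $\pi_i(z)=D_i/(z+D_i)$ and
\[
H(z)=zI+V^TDV-zP_1V^T\bar\pi(z)VP_1 ,
\]
where the bar still denotes conditional expectation. We have $\im\frac{zd}{z+d}=\frac{d^2}{|z+d|^2}\im z$. By \eqref{e:D} and \eqref{e:budget}, $\im H(z)\succeq(1-\beta_2)(\im z)I$ on $\Omega$. Hence $G(z)=H(z)^{-1}$ is analytic there, and
\begin{equation}\label{e:G}
\im G(z)\preceq0,\qquad\|G(z)\|\le\frac1{(1-\beta_2)\im z}.
\end{equation}
We show that
\begin{equation}\label{e:law}
\E\tr G(z_0)=\frac n{z_0}+o(n),\qquad\E\sum\chi_i\Big|v_i^TG(z_0)v_i-\frac1{z_0+D_i}\Big|=o(n).
\end{equation}

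First fix $z$ with $\im z\ge C_1$, where $C_1$ is large. Let $\Delta=\bar\pi(z)-\pi(z)$ and $\Delta'=\Delta(I+\Delta)^{-1}$. Then $|\Delta_i|\le C\omega_i/|z|\le\frac12$, and
\[
-\Delta_i'=D_i/z-\bar\pi_i+O(\bar\chi_i\omega_i).
\]
Thus $H/z=I-V^T\Delta'V+E$. The error $E$ is the sum of a matrix of expected trace norm $o(n)$, by \eqref{e:small}, and a matrix of expected rank $o(n)$. Both are bounded in every norm $\|\cdot\|_r$ by \eqref{e:moments}. Hence $\|E\|_r\to0$ for every $r$.

For fixed $k\ge1$, let $G_k=I+V^T\Delta\sum_{j<k}(\Psi\Delta)^jV$. Using $VV^T=I+\Psi$, we get
\begin{align}
VG_k&=(I+\Delta)\sum_{j<k}(\Psi\Delta)^jV+(\Psi\Delta)^kV,\label{e:VG}\\
(I-V^T\Delta'V)G_k&=I-\mathcal R_k,\qquad\mathcal R_k=V^T\Delta'(\Psi\Delta)^kV.\notag
\end{align}
Write $\mathcal R_k$ as a product of $V^T\omega^{1/2}$, its transpose, $k$ copies of $\omega^{1/2}\Psi\omega^{1/2}$, and $k+1$ diagonal matrices of norm at most $C/|z|$. H\"older's inequality and \eqref{e:moments} give $\limsup\|\mathcal R_k\|_2\le(Ck/|z|)^{k+1}$. The same argument bounds $\|G_k\|_4$. Since $G-G_k/z=G(\mathcal R_k-EG_k)$,
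\begin{equation}\label{e:remainder}
\limsup_n\|G-G_k/z\|_2\le C(Ck/|z|)^{k+1}.
\end{equation}

By Lemma \ref{l:pin}, $\E\sum_i|(\Psi_j)_{ii}|=o(n)$ for each $j$. Multiply \eqref{e:VG} on the right by $V^T$. Every diagonal term other than $1+\Delta_i$ is a bounded multiple of some $(\Psi_j)_{ii}$. The same holds for the terms of $\tr G_k$ other than $n+\tr\Delta$, and $\E\tr\Delta=0$. Also $1+\Delta_i=z/(z+D_i)+\bar\pi_i$. With \eqref{e:small}, it follows that
\begin{equation}\label{e:Gk}
\E\tr G_k=n+o(n),\qquad\E\sum\chi_i\Big|v_i^TG_kv_i-\frac z{z+D_i}\Big|=o(n).
\end{equation}

Let $\gamma_i$ be arbitrary random numbers of modulus one, not depending on $z$. The functions
\[
\frac1n\E\tr G(z)-\frac1z\qquad\text{and}\qquad\frac1n\E\sum\gamma_i\chi_i\Big(v_i^TG(z)v_i-\frac1{z+D_i}\Big)
\]
are analytic and locally uniformly bounded on $\Omega$. By \eqref{e:moments}, \eqref{e:remainder} and \eqref{e:Gk}, any subsequential limit is at most $C(Ck/|z|)^{k+1}$ in modulus on $\im z\ge C_1$, for every $k$. Taking $k$ proportional to $|z|$ shows that it is $O(e^{-c|z|})$ there. It therefore vanishes on this half-plane, and hence on $\Omega$. Choosing the $\gamma_i$ to cancel the phases at $z_0$ proves \eqref{e:law}.

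\medskip
\emph{Step 5: an admissible matrix.}
Let $Q=-P(\im G(z_0))P/\sin\vartheta$. By \eqref{e:G}, $0\preceq Q\preceq C_0I$. Taking imaginary parts in \eqref{e:law} gives $\E\tr Q=n+o(n)$ and
\[
\E\sum_{i\in\cI}\chi_i\,\Big|u_i^TQu_i-\frac1{|z_0+D_i|^2}\Big|=o(n).
\]
Let $J$ consist of the normals for which $Q$ violates admissibility. None has $g_i>S$. By \eqref{e:D} and \eqref{e:outsideI}, the expected number with $-\ep<g_i\le S$ is $o(n)$, off the exceptional event of Step 2. The remaining ones are counted in \eqref{e:floor}. By \eqref{e:freeze}, $Q^J$ is admissible and has expected trace at least $n-\ep n/(2T)-o(n)$.
\end{proof}

\section{Summary}

The table gives the leading terms of the bounds for coverings by unit balls. Both upper bounds are attained by the construction in \cite{Bukh}.

\begin{table}[h]
\centering
\caption{Bounds as $n\to\infty$.}
\begin{tabular}{l|c|c|c}
Quantity & Earlier lower bound & This paper & Upper bound\\ \hline
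Multiplicity & $n$ & $en$ & $1.796\,n\ln n$\\
Density, if $M\le\exp(n^{1/10})$ & $e^{-3/2}n$ & $en$ & $\frac12n\ln n$
\end{tabular}
\end{table}

\section{Comments}\label{s:comments}

\subsection{Why the Constant is $e$}

The following heuristic is not used in the proofs. For independent random normals, a walk can keep its full speed while its standard deviation along $u_i$ is multiplied by $\sigma_i$, provided $\sum(1-\sigma_i)^2\le n$. Let $N(y)$ be the number of hyperplanes within distance $y$. In a steady state, $\sigma^2N'=N$ and $N(y)\sim\theta e^y$. Maximizing $\theta$ subject to $N(0)=0$ gives $\sigma=N/(N+n)$ and $\theta=en$. This is the profile in \eqref{e:e}.

\subsection{Related Methods}

The typical point and the radius of its cell are taken from \cite{BO}. Pair counts for overlapping balls go back to Erd\H{o}s, Few and Rogers \cite{EFR}. The walk before time $0$ is that of Lovett and Meka \cite{LM}, and choosing increments by a semidefinite program is due to Bansal \cite{Bansal}. Incremental walks for random optimization problems appear in Subag \cite{Subag} and, for random halfspaces, in El Alaoui and Sellke \cite{ES}. A quadratic budget of the above kind appears for Gaussian data in Montanari and Zhou \cite{MZ}.

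The comparison of diffusions through convex test functions is classical; see \cite{Hobson}. Equation \eqref{e:law} is a form of the Marchenko--Pastur equation \cite{MP}. Deterministic matrices with small entries are known to behave like random ones after conjugation by independent signs \cite{AF,DLS}. No such signs are available here. Lemma \ref{l:pin} uses instead the device of revealing a few coordinates, due to Montanari \cite{Mon} and to Raghavendra and Tan \cite{RT}.

\subsection{The Multiplicity Hypothesis}

The hypothesis of Theorem \ref{t:density} is used only for the pair count in Proposition \ref{p:local}. Without it, a typical point may lie near many pairs of spheres with strongly correlated normals, and $\Psi$ need not be flat. We do not know whether the density bound $(e-o(1))n$ holds for such coverings. It also remains open whether the least multiplicity, or the least density, grows faster than linearly.

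\end{document}
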